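# A central limit theorem for the minimal Euclidean matching in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the minimal matching of $n$ uniform random points in $[0,1]^d$ is asymptotically normal for every $d\ge3$, with variance asymptotic to a positive constant times $n^{1-2/d}$. The planar case was settled recently by Su, by a method tied to dimension two. Following Neininger's treatment of Quicksort, we use a pathwise divide-and-conquer recurrence whose toll term depends on the subproblems. The main step is to show that the centered toll is negligible, although its a priori size is much larger than the fluctuations.

## 1. Introduction

Let $\Lambda_n$ be the minimum total Euclidean length of a matching with $\lfloor n/2\rfloor$ edges on $n$ independent uniform points in $[0,1]^d$.

**Previous results.** For $d\ge 2$ one has $n^{1/d-1}\,\mathbb E\Lambda_n\to\beta\in(0,\infty)$. This goes back to Papadimitriou [P]; see [St, Y]. Rhee [R] proved concentration inequalities, and Feng [F] recently obtained variance bounds of sharp order for $d\ge2$. The central limit theorem is listed as an open problem in Chatterjee's ICM survey [C, Section 5].

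In November 2026, Su [Su] proved the central limit theorem for $d=2$, together with that for the planar travelling salesman problem. At unit density, cutting out a cube of side $\ell$ causes an error of surface order $\ell^{d-1}$, while the fluctuations have order $\ell^{d/2}$. Su's argument relies on the equality of these orders when $d=2$.

In higher dimensions, central limit theorems are known for other models, such as the minimal spanning tree [KL] and the lattice monomer–dimer ground state [KR]. To my knowledge, none was known for $\Lambda_n$ in any dimension $d\ge3$, nor was the normalized variance known to converge.

**Theorem 1.** *Let $d\ge3$, let $\alpha=(1-1/d)\beta$, and let $\kappa_d$ be the volume of the unit ball. There is a finite constant*
$$\sigma^2\ \ge\ \frac{4\kappa_d\,\alpha^{d+2}}{(d+1)(d+2)}>0$$
*such that*
$$n^{1/d-1/2}\,(\Lambda_n-\mathbb E\Lambda_n)\longrightarrow \mathcal N(0,\sigma^2)$$
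*in distribution and with all moments. In particular, $\operatorname{Var}\Lambda_n\sim\sigma^2n^{1-2/d}$. For a Poisson$(n)$ number of points, the limit law is $\mathcal N(0,\sigma^2+\alpha^2)$.*

Together with [Su], this settles the problem for all $d\ge2$. The proof gives no rate of convergence.

**The recurrence.** Configurations are finite multisets of points, and $+$ denotes their union. For $|X|$ even, let $L(X)$ be the length of a minimal perfect matching. For a half-open cube $Q$ with lowest corner $q$, put $L_Q(X)=L(X\cap Q)$ if $|X\cap Q|$ is even, and $L_Q(X)=L((X\cap Q)+q)$ otherwise.

Divide $Q=[0,k\ell)^d$ into $k^d$ *cells* $Q_a$ of side $\ell$, and define the *toll* $b$ by
$$L_Q(X)=\sum_a L_{Q_a}(X)+b(X).\tag{1}$$

**Theorem 2.** *Let $d\ge3$ and let $P$ be a Poisson process of unit intensity on $Q$. Then*
$$\lim_{\ell\to\infty}\ \sup_{k\ge1}\ (k\ell)^{-d}\operatorname{Var}b(P)=0 .$$

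The idea taken from Neininger [N] is that a pathwise recurrence such as (1) still contracts in the Zolotarev metric when the toll depends on the subproblems, provided the centered toll is small in norm. Theorem 2 supplies this smallness.

To prove Theorem 2, we study the alternating cycles on which the global optimum and the cell optima disagree.

1. Odd-cut duality shows that two distant parts of this system of cycles rarely meet in a bounded region (Section 3.2).
2. A region visited by only one arc can be switched from one matching to the other at a cost comparable to its diameter. A perturbation argument in the spirit of Aizenman and Wehr [AW] (see also [DHP]) then shows that a smoothed gradient of $b$ is small (Sections 3.3 and 3.4).
3. Adding two coincident points does not change $L$. This turns the gradient estimate into a variance estimate (Section 4).

Disagreement paths are also central in [KR], and parity is used for variance bounds in [F]. The corner convention, the passage from a toll estimate to a variance limit, and the count window in Section 5 parallel [Su].

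## 2. Preliminaries

Throughout, $d\ge3$. Constants $C,c$ depend only on $d$, unless subscripts indicate otherwise. We write $\operatorname{len}(G)$ for the total edge length of a multigraph $G$.

### 2.1 Standard facts

The edges of a multigraph decompose into cycles and paths that pair its odd-degree vertices. By the triangle inequality,
$$L(\{\text{odd-degree vertices of }G\})\le \operatorname{len}(G).\tag{2}$$
Consequently, for $x,z\in Q$,
$$\begin{gathered}|L_Q(X+x)-L_Q(X+z)|\le|x-z|,\qquad |L_Q(X+x+z)-L_Q(X)|\le|x-z|,\\ |L_Q(X+x)-L_Q(X)|\le\operatorname{diam}Q.\end{gathered}\tag{3}$$

We use the following known results.

**(A)** Any $j$ points in a cube of side $t$ lie on a closed tour of length at most $Ctj^{1-1/d}$. For a unit Poisson process $P$, the mean $\mu(t)=\mathbb EL_{[0,t)^d}(P)$ satisfies $\mu(t)/t^d\to\beta$. See [St, Y].

**(B)** (Edmonds and Johnson [EJ].) Let $|V|$ be even. For $S\subset V$, let $\partial S$ be the set of pairs with exactly one element in $S$. There are numbers $y_S\ge0$, indexed by the odd sets $S$ with $|S|\le|V|/2$, such that
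$$\sum_Sy_S=L(V),\qquad \operatorname{slack}(e):=|e|-\sum_{S:\,e\in\partial S}y_S\ge0\quad\text{for every pair }e.$$
This is the duality between $T$-joins and $T$-cuts with $T=V$, combined with (2).

**(C)** We use the Mecke formula and the Fock space identity [LP, Theorems 4.1, 4.4 and 18.6]. With $D_xF(X)=F(X+x)-F(X)$, the latter states, for square-integrable $F(P)$, that
$$\operatorname{Var}F(P)=\sum_{j\ge1}\frac1{j!}\int_{Q^j}\big(\mathbb ED_{x_1}\cdots D_{x_j}F(P)\big)^2\,dx_1\cdots dx_j.\tag{4}$$
Let $P_s$ denote a Poisson process of intensity $s$ on $Q$, and put $\varphi_s(x;Y)=\mathbb ED_xF(Y+P_{1-s})$. Applying the Fock identity at intensity $s$ to $\varphi_s(x;\cdot)$ and integrating over $s$ gives
$$\operatorname{Var}F(P)=\int_0^1\!\int_Q\mathbb E\,\varphi_s(x;P_s)^2\,dx\,ds.\tag{5}$$

### 2.2 Two parity couplings

**Lemma 3.** *Let $Q$ have side $t$, let $Y$ be a fixed configuration, and let $U_j$ consist of $j$ independent uniform points in $Q$. Put $g(j)=\mathbb EL_Q(Y+U_j)$. Then, for $p<\infty$,*
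$$|g(j+2)-g(j)|\le Ct(j+1)^{-1/d},\qquad |g(j+1)-g(j)|\le Ct,\tag{6}$$
$$\|L_Q(Y+U_j)-g(j)\|_p\le C_p\,t\,j^{1/2-1/d}.\tag{7}$$
*Moreover, $\|L_Q(P)-\mu(t)\|_4\le Ct^{d/2}$ for $t\ge1$.*

*Proof.* We first show that for all $x,z\in Q$,
$$|\mathbb EL_Q(Y+U_j+x+z)-g(j)|\le Ct(j+1)^{-1/d}.\tag{8}$$
By (3) we may assume $j\ge1$ and $x\ne z$. Grow the two cubes $x+r(Q-x)$ and $z+r(Q-z)$, $0\le r\le1$. They lie in $Q$ and have equal volume. Let $r_0$ be the time at which they first touch, and $r_1$ the time at which one of them first meets a sample point. Since $\mathbb P(r_1>r)\le(1-r^d)^j$, we have $\mathbb Er_1\le C(j+1)^{-1/d}$.

We construct a copy $U_j'$ of $U_j$. If $r_1\ge r_0$, put $U_j'=U_j$; in this case $|x-z|\le2\sqrt d\,tr_1$. If $r_1<r_0$, then, given $r_1$ and the other points, the first point found is equally likely to have been found by either cube. Obtain $U_j'$ by resampling this point from its conditional law on the other cube. In both cases (3) gives
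$$|L_Q(Y+U_j+x+z)-L_Q(Y+U_j')|\le2\sqrt d\,tr_1 .$$
This proves (8), and (6) follows from (8) and (3).

Apply (8) with $Y+x$ in place of $Y$, and remove the double point $2x$ using (3). This bounds $|\mathbb EL_Q(Y+U_j+z)-\mathbb EL_Q(Y+U_j+x)|$ by the right side of (8). So, when the sample is revealed point by point, the martingale increment that leaves $i$ points unrevealed is at most $Ct(i+1)^{-1/d}$. Since $d\ge3$, Azuma's inequality gives (7).

Finally, summing (6) gives $|g(j)-g(\lceil t^d\rceil)|\le C(t+|j-t^d|)$. Together with (7) and conditioning on $|P|$, this proves the last claim. ∎

**Lemma 4.** *Let $Q$ be a cube, $x\in Q$ and $0<\rho\le1$. Let $z$ be the point nearest to $x$ of a Poisson process of intensity $2\rho$ on $Q$, if there is one. Given $z$, let $W$ be Poisson of intensity $\rho$ on $Q\setminus B(x,|x-z|)$. If $\Psi$ grows at most polynomially in the number of points, then*
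$$\begin{aligned}\mathbb ED_x\Psi(P_\rho)={}&\tfrac12\,\mathbb E\Big[\big(\Psi(W+x+z)-\Psi(W)\big)+\big(\Psi(W+x)-\Psi(W+z)\big);\ z\text{ exists}\Big]\\&+e^{-2\rho|Q|}D_x\Psi(\varnothing).\end{aligned}\tag{9}$$
*Also $\mathbb P(z\text{ exists},\,|x-z|>r)\le e^{-c\rho r^d}$, and the law of $(z,W)$ has density at most $2\rho$ with respect to $dz\otimes\operatorname{Law}(P_\rho)$.*

*Proof.* Keep each point of the process of intensity $2\rho$ with probability $1/2$. The result is a copy of $P_\rho$. When $z$ exists, it equals $W+z$ or $W$ with equal probability. Regrouping terms gives (9). The tail bound follows from $|B(x,r)\cap Q|\ge cr^d$ for $r\le\operatorname{diam}Q$. With $v=|B(x,|x-z|)\cap Q|$, the density of $z$ is $2\rho e^{-2\rho v}$, and the conditional density of $W$ is at most $e^{\rho v}$. ∎

In particular, suppose both differences in (9) are at most $|x-z|+C$ in absolute value, and $|D_x\Psi(\varnothing)|\le\operatorname{diam}Q$. Then
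$$|\mathbb ED_x\Psi(P_\rho)|\le C\rho^{-1/d}.\tag{10}$$

## 3. The smoothed gradient of the toll

In Sections 3 and 4, fix an arbitrary sequence of pairs $(\ell,k)$ with $\ell\to\infty$. Put $t=k\ell$ and $n=t^d$. The symbols $o(\cdot)$ and $\limsup$ refer to this sequence, with all other parameters fixed. We must show that $\operatorname{Var}b(P)=o(n)$.

### 3.1 Setup

**Noise.** Fix $\eta\in(0,1]$. Write $P=\{p_i\}$, and let $G_i$ be independent standard Gaussian vectors. For $p_i\in Q_a$ put
$$X_i=\pi_a(p_i+\eta G_i),$$
where $\pi_a$ folds $\mathbb R^d$ onto $\overline{Q_a}$ by coordinatewise reflection. The map $\pi_a$ is 1-Lipschitz. The transition density from $p_i$ to $X_i$ is symmetric and at most $C_\eta$. Hence $X=\{X_i\}$ is again a unit Poisson process on $Q$. We identify the index $i$ with the vertex $X_i$.

For $z\neq z'$, the level sets of $x\mapsto|x-z'|-|x-z|$ are Lebesgue-null. So, almost surely, distinct perfect matchings of any set consisting of points of $X$ and at most one corner have distinct lengths.

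**Two matchings.** Let $V$ be whichever of $X$ and $X+q$ has even size, and let $M$ be its optimal matching. Let $M^a$ be the optimal matching that defines $L_{Q_a}(X)$.

Take the union of the $M^a$ and delete the edges to the corners. At most $k^d+1$ vertices of $V$ are left uncovered. Match these optimally among themselves by *patch edges*, and call the resulting perfect matching $M'$.

Put $\Delta=\operatorname{len}(M')-\operatorname{len}(M)\ge0$. By (A),
$$\mathbb E\Delta\le k^d\mu(\ell)+Ctk^{d-1}-\mu(t)=o(n).\tag{11}$$
Both matchings have expected length at most $Cn$.

Call a vertex *marked* if it is an endpoint of a patch edge, of an $M$-edge containing $q$, or of an $M$-edge joining different cells. An $M$-edge joining different cells either is longer than $\sqrt\ell$ or has an endpoint within $\sqrt\ell$ of a cell boundary. Therefore
$$\mathbb E\,\#\{\text{marked vertices}\}=o(n).\tag{12}$$

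The graph $H=(V,M\triangle M')$ consists of isolated vertices and alternating cycles. **Every cycle of $H$ contains a marked vertex.** Otherwise the cycle would lie in one cell and could be switched in both $M$ and $M^a$. Optimality of both would then force a tie.

**Gradients.** Let $u_i$ be the unit vector pointing to $X_i$ from its partner in $M$. Define $u_i'$ in the same way using $M^a$. Almost surely $\nabla_{X_i}b(X)=u_i-u_i'$. Put
$$w_i=\mathbb E[u_i-u_i'\mid P],\qquad\text{so that } |w_i|\le2 .$$

**Proposition 5.** *For every fixed $\eta$, we have $\mathbb E\sum_i|w_i|^2=o(n)$.*

**Blocks.** Fix $R\ge1$. A *block* is a cube of the grid $R\mathbb Z^d$ that lies in a cell, at distance at least $\sqrt\ell$ from the boundary of that cell. There are at most $n/R^d$ blocks, and they cover $Q$ up to volume $o(n)$.

For a block $B$, let $I_B=\{i:p_i\in B\}$, and let $d_B$ be the diameter of $\{X_i:i\in I_B\}$. Note that $I_B$ depends only on $P$. Since $d_B\le\sqrt d\,R+2\max_{i\in I_B}|G_i|$,
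$$\mathbb Ed_B\le CR,\qquad \mathbb E\big[|I_B|\,d_B^2\big]\le C_R.\tag{13}$$

### 3.2 Distant parts of $H$ rarely meet

Fix an integer $m\ge2$. Call $v\in I_B$ *crowded* if $v$ lies on a cycle of $H$ and there is a $v'\in I_B$ such that

- $v'$ lies on a cycle of $H$ with more than $m$ vertices, and
- $\operatorname{dist}_H(v,v')>m$, where the distance between different cycles is infinite.

**Lemma 6.** *For fixed $\eta$ and $R$,*
$$\lim_{m\to\infty}\ \limsup\ n^{-1}\,\mathbb E\,\#\{\text{crowded vertices}\}=0 .$$

*Proof.* For an edge $e$ of $H$, let $\operatorname{sgn}(e)=1$ if $e\in M'$ and $\operatorname{sgn}(e)=-1$ if $e\in M$. Orient every cycle.

*Step 1: signed lengths are almost increments of a potential.* Take $(y_S)$ from (B). Every perfect matching $M''$ of $V$ crosses every odd cut an odd number of times, and
$$\operatorname{len}(M'')-L(V)=\sum_{e\in M''}\operatorname{slack}(e)+\sum_Sy_S\big(|M''\cap\partial S|-1\big).\tag{14}$$
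Thus the edges of $M$ have no slack, and $|M\cap\partial S|=1$ whenever $y_S>0$. We consider only sets with $y_S>0$.

Call $S$ *good* if $|S|\le m$ and exactly two edges of $H$ lie in $\partial S$, one from $M$ and one from $M'$. A cycle crosses a cut an even number of times, so these two edges lie on the same cycle $C_S$, and $S\cap C_S$ is an arc. Let $\epsilon_S$ be the sign of the edge by which $C_S$ enters $S$. The edge by which it leaves has the opposite sign. Define
$$\Phi(v)=\sum_{S\text{ good}:\ v\in S\cap C_S}\epsilon_S\,y_S .$$
For every oriented edge $e=(v,v^+)$ of $H$ we then have
$$\operatorname{sgn}(e)|e|=\Phi(v^+)-\Phi(v)+\operatorname{err}(e),\qquad |\operatorname{err}(e)|=\operatorname{slack}(e)+\sum_{S\text{ not good}:\,e\in\partial S}y_S.\tag{15}$$

If $j=|M'\cap\partial S|\ge3$, then $H$ crosses $\partial S$ at most $j+1\le2(j-1)$ times. If $j=1$, then $H$ crosses $\partial S$ either not at all or once with each sign. Hence (14) gives
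$$\sum_{e\in H}|\operatorname{err}(e)|\le2\Delta+2\sum_{|S|>m}y_S .$$

To bound the last sum, keep each vertex of $V$ independently with probability $1/m$, and take a shortest tour through the kept vertices. By (A), its expected length is at most $Ct(|V|/m)^{1-1/d}$. If $m<|S|\le|V|/2$, the tour crosses $\partial S$ with probability at least $(1-e^{-1})^2$. By (B), its length is at least the total weight of the cuts it crosses. So $\sum_{|S|>m}y_S\le Ct(|V|/m)^{1-1/d}$. With (11), this yields
$$\mathbb E\sum_{e\in H}|\operatorname{err}(e)|\le Cm^{1/d-1}n+o(n).\tag{16}$$

*Step 2: the potential is bounded at crowded vertices.* Let $v\in I_B$ be crowded, with $v'$ as in the definition. Let $S$ be good with $v\in S\cap C_S$. We claim that $v'\notin S$.

If $v'\in S\cap C_S$, then $\operatorname{dist}_H(v,v')<m$. If $v'\in S$ lies on another cycle, that cycle does not cross $\partial S$, so it lies inside $S$ and has at most $m$ vertices. Both cases are excluded.

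Thus every set contributing to $\Phi(v)$ separates $v$ from $v'$. By (B), $|\Phi(v)|\le|v-v'|\le d_B$. By (13),
$$\mathbb E\sum_{v\text{ crowded}}\Phi(v)^2\le C_R\,n.\tag{17}$$

*Step 3: averages along the cycles.* For a crowded vertex $v$, let $(v_j)_{j\in\mathbb Z}$ list periodically the successive crowded vertices of its cycle, with $v_0=v$. Define
$$A_K(v)=\frac1K\sum_{j=1}^K\ \sum_{e\text{ on the walk from }v_{-j}\text{ to }v_j}\operatorname{sgn}(e)|e| .$$
The walk passes through $v_{-j},v_{-j+1},\dots,v_j$ and may wind around the cycle; edges are counted with multiplicity. The quantity $A_K(v)$ depends neither on the orientation nor on $(y_S)$.

By (15), $A_K=\bar A_K+E_K$, where
$$\bar A_K(v)=\frac1K\sum_{j=1}^K\big(\Phi(v_j)-\Phi(v_{-j})\big),\qquad \sum_{v\text{ crowded}}|E_K(v)|\le2K\sum_{e\in H}|\operatorname{err}(e)|.\tag{18}$$
The inequality holds because, for fixed $j$, the walks together cover each edge at most $2j$ times.

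On the crowded vertices of one cycle, $\Phi\mapsto\bar A_K$ is a cyclic convolution. Its Fourier multiplier at $\theta\in[-\pi,\pi]$ has modulus
$$\Big|\frac2K\sum_{j=1}^K\sin j\theta\Big|\le C\min\big(K|\theta|,\,(K|\theta|)^{-1}\big).$$
The sum of the squares over $K=2,4,8,\dots$ is bounded uniformly in $\theta$. Parseval's identity and (17) give
$$\mathbb E\sum_{r\ge1}\ \sum_{v\text{ crowded}}\bar A_{2^r}(v)^2\le C_R\,n.\tag{19}$$

*Step 4: $A_K$ is rarely small.* We claim that there is a function $\omega$, depending only on $d$ and $\eta$, with $\omega(\delta)\to0$ as $\delta\to0$, such that
$$\mathbb E\,\#\{v\text{ crowded}:|A_K(v)|\le2\delta\}\le\omega(\delta)\,n+o(n).\tag{20}$$

Freeze $P$ and all $X_j$ with $j\ne i$. Suppose that $i$ is crowded and unmarked, with $M$-partner $z$ and $M'$-partner $z'\neq z$. Then $M$ consists of the edge $iz$ and the optimal matching of the remaining, frozen, vertices. In the same way, $z'$ determines the optimum in the cell of $i$, and hence all of $M'$. So $(z,z')$ determines the labelled graph $H$. Since the sets $I_B$ are frozen, it also determines the set of crowded vertices.

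Each walk in the definition of $A_K(i)$ uses the two edges at $i$ equally often, because $v_j=i$ exactly when $v_{-j}=i$. It uses each of them at least once. Therefore
$$A_K(i)=\lambda\big(|X_i-z'|-|X_i-z|-h\big),$$
where $\lambda\ge1$ and $h$ depend only on $(z,z')$ and the frozen data.

Fix $D\ge1$. Discard the vertices $i$ that are marked, have $|X_i-p_i|>D$, or have an incident edge of $H$ longer than $D$. Their expected number is at most $Cn/D+o(n)$. For every remaining vertex, $z$ and $z'$ lie within $2D$ of $p_i$. Put
$$\chi_{\delta,D}(z,z')=\sup_{h\in\mathbb R}\operatorname{Leb}\big\{x:\ |x|\le D,\ \big||x-z'|-|x-z|-h\big|\le2\delta\big\}.$$
Take a union bound over $(z,z')$, use the bound $C_\eta$ on the conditional density of $X_i$, and apply the Mecke formula. The left side of (20) is then at most
$$\frac{Cn}D+C_\eta\,n\iint_{|z|,|z'|\le2D}\chi_{\delta,D}(z,z')\,dz\,dz'+o(n).$$
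For $z\ne z'$, the image of Lebesgue measure on the ball under $x\mapsto|x-z'|-|x-z|$ has no atoms. Hence $\chi_{\delta,D}(z,z')\to0$ as $\delta\to0$. Dominated convergence, followed by optimization over $D$, proves (20).

*Step 5: conclusion.* For each $K$, every crowded vertex satisfies at least one of $|A_K|\le2\delta$, $|\bar A_K|>\delta$ and $|E_K|>\delta$. Average this over $K=2,4,\dots,2^J$, and use (16) and (18)–(20):
$$\limsup\frac{\mathbb E\,\#\{\text{crowded vertices}\}}{n}\le\omega(\delta)+\frac{C_R}{J\delta^2}+\frac{C\,2^J\,m^{1/d-1}}{\delta}.$$
Let $m\to\infty$, then $J\to\infty$, then $\delta\to0$. ∎

### 3.3 Nearly optimal matchings have nearly the same smoothed gradient

**Lemma 7.** *Let $B$ be a block. Let $M''$ be any random perfect matching of $V$, with unit vectors $u_i''$ defined like the $u_i$. For fixed $\theta\in(0,1]$,*
$$\mathbb E\sum_{i\in I_B}w_i\cdot(u_i-u_i'')\le\frac{\mathbb E[\operatorname{len}(M'')-\operatorname{len}(M)]}{\theta}+C_\eta\,\theta R^{3d/2}+o(1),$$
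*uniformly in $B$ and $M''$.*

*Proof.* Write $I=I_B$. For real $\vartheta$, let $f(\vartheta)$ be the optimal cost of $V$ after each $X_i$, $i\in I$, is replaced by $\pi_a(p_i+\eta G_i+\vartheta w_i)$. Then $f$ is $2|I|$-Lipschitz and $f(0)=\operatorname{len}(M)$.

Condition on $P$. The vector $w=(w_i)_{i\in I}$ is now deterministic, with $|w|\le2|I|^{1/2}$; we may assume $w\neq0$. Averaging over the component of the noise parallel to $w$ convolves a $2|I|$-Lipschitz function of $\vartheta$ with a Gaussian density of standard deviation $\eta/|w|$. The second derivative of this convolution is at most $2|I||w|/\eta$ in absolute value. Hence
$$\big|\mathbb E[f(\theta)+f(-\theta)-2f(0)]\big|\le4\eta^{-1}\theta^2\,\mathbb E|I|^{3/2}\le C_\eta\theta^2R^{3d/2}.\tag{21}$$

Let $\mathcal E$ be the event that $|G_i|+2<\sqrt\ell$ for all $i\in I$. On $\mathcal E$, none of these points is folded for $|\vartheta|\le1$. Put
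$$\Xi=\sum_{i\in I}\operatorname{dist}(X_i,V\setminus\{X_i\})^{-1}.$$
The Mecke formula and the local integrability of $1/|x|$ give $\mathbb E[\Xi;\mathcal E]\le CR^d$.

Use the inequality $|x+h|\le|x|+x\cdot h/|x|+|h|^2/(2|x|)$, with $M''$ as a competitor at $\theta$ and $M$ as a competitor at $-\theta$. On $\mathcal E$ this gives
$$f(\theta)\le \operatorname{len}(M'')+\theta\sum_Iw_i\cdot u_i''+8\theta^2\Xi,\qquad f(-\theta)\le \operatorname{len}(M)-\theta\sum_Iw_i\cdot u_i+8\theta^2\Xi .$$
Adding the two inequalities,
$$\theta\sum_Iw_i\cdot(u_i-u_i'')+\big[f(\theta)+f(-\theta)-2f(0)\big]\le \operatorname{len}(M'')-\operatorname{len}(M)+16\theta^2\Xi .$$
Off $\mathcal E$, the left side is at most $8\theta|I|$, and $\mathbb E[|I|;\mathcal E^c]=o(1)$. Take expectations, use (21), and divide by $\theta$. ∎

### 3.4 Proof of Proposition 5

Call a block $B$ *clean* if no vertex of $I_B$ is crowded or lies within $H$-distance $m$ of a marked vertex. Then
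$$\#\{\text{unclean blocks}\}\le\#\{\text{crowded vertices}\}+(2m+1)\,\#\{\text{marked vertices}\}.\tag{22}$$

**Claim.** If $B$ is clean, there is a perfect matching $M''$ of $V$ with $\operatorname{len}(M'')\le \operatorname{len}(M)+2d_B$ and with $u_i''=u_i'$ for all but at most six $i\in I_B$.

If at most one vertex of $I_B$ lies on a cycle of $H$, take $M''=M$. Otherwise, choose such a vertex $v$. Every cycle meeting $I_B$ contains a marked vertex at distance more than $m$ from $I_B$, so it has more than $2m+1$ vertices. Since $v$ is not crowded, all vertices of $I_B$ that lie on cycles lie on the arc of radius $m$ around $v$.

Let $\gamma$ be the shortest subarc of this arc that contains all of them. Its endpoints $x,z$ belong to $I_B$. It has no marked vertex, so it lies in one cell $Q_a$, and its $M'$-edges belong to $M^a$.

All degrees in the multigraph $(M^a\triangle\gamma)+xz$ are odd. By (2) and the optimality of $M^a$,
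$$\operatorname{len}(\gamma\cap M')-\operatorname{len}(\gamma\cap M)\le|x-z| .$$
So the multigraph $(M\triangle\gamma)+xz$ has length at most $\operatorname{len}(M)+2|x-z|$. In this multigraph, $x$ and $z$ have degree 1 or 3, and all other vertices have degree 1. Hence the component containing $xz$ has at most six vertices.

Replace that component by an optimal matching of its vertices, which by (2) does not increase the length. Call the result $M''$. Every vertex of $I_B$ outside the component is either interior to $\gamma$ or isolated in $H$, so it has its $M'$-partner. This proves the claim.

For unclean blocks take $M''=M$. For every block,
$$\sum_{I_B}w_i\cdot(u_i-u_i')\le\sum_{I_B}w_i\cdot(u_i-u_i'')+24+4|I_B|\,\mathbf 1\{B\text{ unclean}\}.$$
Apply Lemma 7 with $\theta=R^{1/2-3d/4}$, and use (13). The first sum on the right has expectation at most $C_\eta R^{1/2+3d/4}+o(1)$.

By the definition of $w_i$, we have $\mathbb E\sum_i|w_i|^2=\mathbb E\sum_iw_i\cdot(u_i-u_i')$. Indices with $p_i$ outside the blocks contribute $o(n)$. Sum over the blocks, and use Cauchy–Schwarz, (22) and (12):
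$$\limsup\frac1n\,\mathbb E\sum_i|w_i|^2\le C_\eta R^{1/2-d/4}+24R^{-d}+C_R\limsup\Big(\frac{\mathbb E\,\#\{\text{crowded vertices}\}}n\Big)^{1/2}.$$
Let $m\to\infty$, using Lemma 6, and then let $R\to\infty$. Since $d\ge3$, the right side tends to zero. ∎

## 4. Proof of Theorem 2

For a deterministic configuration $Y$, let $F(Y)$ be the expected toll after the noise of Section 3.1 is applied to $Y$. Thus $F(P)=\mathbb E[b(X)\mid P]$. Since $|\nabla_{G_i}b(X)|\le2\eta$, the Gaussian Poincaré inequality gives
$$\operatorname{Var}b(P)=\operatorname{Var}b(X)\le4\eta^2n+\operatorname{Var}F(P).\tag{23}$$

**Properties of $F$.** Write $F=F_Q-\sum_aF_{Q_a}$, following (1). Let $Q'$ be $Q$ or a cell, and let $x,z\in Q'$. By (3),
$$\begin{gathered}|F_{Q'}(Y+x)-F_{Q'}(Y+z)|\le|x-z|+C\eta,\\ |F_{Q'}(Y+x+z)-F_{Q'}(Y)|\le|x-z|+C\eta,\qquad|D_xF_{Q'}(Y)|\le\operatorname{diam}Q'.\end{gathered}\tag{24}$$
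Inside each cell, $x\mapsto F(Y+x)$ is smooth, with gradient of norm at most 2.

Differentiating under the expectation shows that $\nabla_{p_i}F(P)$ differs from $w_i$ by at most $4\,\mathbb P(p_i+\eta G_i\notin Q_a\mid P)$, where $p_i\in Q_a$. These probabilities have expected sum $o(n)$. Proposition 5 and the Mecke formula therefore give
$$\int_Q\mathbb E\,|\nabla_xF(P+x)|^2\,dx=o(n).\tag{25}$$

Let $\varphi_s$ be the function in (5) for this $F$. Apply (10) separately to $F_Q(Y+\cdot)$ on $Q$, and to $F_{Q_a}(Y+\cdot)$ on the cell containing $x$. By (24),
$$|\varphi_s(x;Y)|\le C(1-s)^{-1/d}.\tag{26}$$
We will show that, for each fixed $s\in(0,1)$,
$$\limsup\frac1n\int_Q\mathbb E\,|\varphi_s(x;P_s)|\,dx\le C\eta.\tag{27}$$

**Proof of (27).** Put $\rho=(1-s)/2$ and $\Psi(Y)=\mathbb EF(Y+P_\rho)$. Then $\varphi_s(x;Y)=\mathbb ED_x\Psi(Y+P_\rho)$. Let $P'$ be Poisson of intensity $s+\rho=1-\rho\ge1/2$, and put $\psi(y;Y)=|\nabla_y\Psi(Y+y)|\le2$. By (25) and Jensen's inequality,
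$$\int_Q\mathbb E\,\psi(y;P')^2\,dy=o(n).\tag{28}$$

By (26), it suffices to integrate over those $x$ at distance at least $\sqrt\ell$ from the cell boundaries. Fix $r\ge1$, take $\sqrt\ell>r$, and apply (9) to $\Psi(Y+\cdot)$ on $Q$. There are three contributions.

- The last term of (9) is at most $Cte^{-2\rho n}=o(1)$.
- On $\{|x-z|>r\}$, both differences in (9) are at most $C|x-z|^2$. This follows from (24), since $\ell\le|x-z|^2$ when $z$ lies in another cell. By the tail bound of Lemma 4, this event contributes at most some $\tau_s(r)$, where $\tau_s(r)\to0$ as $r\to\infty$, uniformly in $x,\ell,k$.
- On $\{|x-z|\le r\}$, replace $\Psi(Y+W)$ by $\Psi(Y+W+2z)$, at a cost of at most $C\eta$ by (24). Then use the density bound of Lemma 4.

Taking $Y=P_s$, we obtain
$$\begin{aligned}\mathbb E|\varphi_s(x;P_s)|\le{}& C\eta+\tau_s(r)+o(1)+\int_{B(x,r)}\mathbb E\,|\Psi(P'+x)-\Psi(P'+z)|\,dz\\&+\int_{B(x,r)}\mathbb E\,|\Psi(P'+z+x)-\Psi(P'+2z)|\,dz .\end{aligned}$$
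We show that both integrals are $o(n)$ after integration over $x$. The segment $y_\theta=z+\theta(x-z)$, $0\le\theta\le1$, lies in one cell.

In the first integral, the difference is at most $r\int_0^1\psi(y_\theta;P')\,d\theta$. The change of variables $(x,z)\mapsto(y_\theta,x-z)$ preserves volume. So the total is at most $C_r\int_Q\mathbb E\psi(y;P')\,dy$, which is $o(n)$ by (28).

In the second integral, the difference is at most $r\int_0^1\psi(y_\theta;P'+z)\,d\theta$. The range $\theta\le\theta_0$ contributes at most $C_r\theta_0n$. For $\theta>\theta_0$, substitute $y=y_\theta$ for $x$. By the Mecke formula, this range contributes at most
$$r\theta_0^{-d}\int_Q\int_{B(y,r)\cap Q}\mathbb E\,\psi(y;P'+z)\,dz\,dy\le2r\theta_0^{-d}\int_Q\mathbb E\big[\,|P'\cap B(y,r)|\;\psi(y;P')\big]\,dy .$$
This is $o(n)$ by Cauchy–Schwarz and (28). Letting $\theta_0\to0$ and then $r\to\infty$ proves (27).

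**Conclusion.** By (26), the quantity $n^{-1}\int_Q\mathbb E\varphi_s(x;P_s)^2dx$ is at most $C(1-s)^{-2/d}$, which is integrable in $s$ because $d\ge3$. By (26) and (27), its upper limit is at most $C\eta(1-s)^{-1/d}$. Formula (5) and the reverse Fatou lemma give $\limsup n^{-1}\operatorname{Var}F(P)\le C\eta$.

By (23), $\limsup n^{-1}\operatorname{Var}b(P)\le C\eta$. Since $\eta$ and the sequence $(\ell,k)$ were arbitrary, Theorem 2 follows. ∎

## 5. Proof of Theorem 1

Let $Q=[0,t)^d$, $L_t=L_Q(P)$ and $N_t=|P|$. Fix $\lambda\in\mathbb R$ and put
$$T_t=t^{-d/2}\big(L_t-\mu(t)-\lambda(N_t-t^d)\big),\qquad \sigma_\lambda(t)=\|T_t\|_2 .$$
Since the count is additive over cells, (1) becomes
$$T_{k\ell}=k^{-d/2}\sum_{a=1}^{k^d}T_\ell^{(a)}+\tilde b_{k,\ell},\qquad\|\tilde b_{k,\ell}\|_2\le\varepsilon(\ell).\tag{29}$$
Here the $T_\ell^{(a)}$ are independent copies of $T_\ell$. By Theorem 2, we may take $\varepsilon(\ell)$ decreasing to zero.

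### 5.1 Convergence of the variance

By (29), $|\sigma_\lambda(k\ell)-\sigma_\lambda(\ell)|\le\varepsilon(\ell)$ for all $k$. If $\ell'\ge\ell$ and $\ell'/\ell$ is rational, comparison with a common multiple gives $|\sigma_\lambda(\ell')-\sigma_\lambda(\ell)|\le2\varepsilon(\ell)$. By scaling and the Poisson series, $\sigma_\lambda$ is continuous, so this bound holds for all $\ell'\ge\ell$.

Thus $\sigma_\lambda(t)$ converges for every $\lambda$. Consequently the limits
$$\tau^2=\lim t^{-d}\operatorname{Var}L_t,\qquad\alpha'=\lim t^{-d}\operatorname{Cov}(L_t,N_t)$$
exist.

Let $h(u)$ be the mean cost in the unit cube at Poisson intensity $u$. Differentiating the Poisson series gives $t\,h'(t^d)=t^{-d}\operatorname{Cov}(L_t,N_t)$. Hence $u^{1/d}h'(u)\to\alpha'$. Since $h(u)\sim\beta u^{1-1/d}$, we get $\alpha'=\alpha$. Define
$$\sigma^2=\tau^2-\alpha^2=\lim t^{-d}\operatorname{Var}(L_t-\alpha N_t).$$

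### 5.2 Positivity

Put $\nu(x)=\mathbb ED_xL_Q(P)$. By (3) and (10), $|\nu|\le C$. By the Mecke formula, $t^{-d}\int_Q\nu=t^{-d}\operatorname{Cov}(L_t,N_t)\to\alpha$. By (3),
$$\mathbb ED_xD_zL_Q(P)=\mathbb E[L_Q(P+x+z)-L_Q(P)]-\nu(x)-\nu(z)\le2|x-z|-2\nu(x).$$
For fixed $y=z-x$, the average of the right side over $x\in Q\cap(Q-y)$ tends to $-2(\alpha-|y|)$.

Keep only the term $j=2$ in (4) for $L_t-\alpha N_t$; second differences of the count vanish. Cauchy–Schwarz in $x$ and Fatou's lemma in $y$ give
$$\sigma^2\ge2\int_{\mathbb R^d}(\alpha-|y|)_+^2\,dy=\frac{4\kappa_d\,\alpha^{d+2}}{(d+1)(d+2)} .$$

### 5.3 Contraction with a dependent toll

For random variables with equal means, equal variances and finite third moments, the Zolotarev distance is
$$\zeta_3(V,W)=\sup\{|\mathbb Ef(V)-\mathbb Ef(W)|:\ f''\text{ is 1-Lipschitz}\}.$$
It is homogeneous of degree three, subadditive over independent summands, and at most $(\mathbb E|V|^3+\mathbb E|W|^3)/6$. Convergence in $\zeta_3$ implies weak convergence.

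Neininger's Lemma 2.1 in [N] states the following, with no independence assumption. If $(V_1,V_2)$ and $(V_1+W_1,V_2+W_2)$ are both such pairs, then
$$\zeta_3(V_1+W_1,V_2+W_2)\le\zeta_3(V_1,V_2)+\sum_{i=1}^2\Big(\frac{\|V_i\|_3^2\|W_i\|_3}2+\frac{\|V_i\|_3\|W_i\|_3^2}2+\frac{\|W_i\|_3^3}6\Big).$$

Let $\mathcal N$ be standard normal, and put $\zeta(t)=\zeta_3(T_t,\sigma_\lambda(t)\mathcal N)$. By Lemma 3, $T_t$ is bounded in $L^4$ for $t\ge1$. So $\zeta$ is bounded, and by (29) the toll $\tilde b_{2,\ell}$ is bounded in $L^4$. Interpolation gives $\|\tilde b_{2,\ell}\|_3\to0$. Apply the lemma with
$$V_1=2^{-d/2}\sum_{a=1}^{2^d}T_\ell^{(a)},\quad W_1=\tilde b_{2,\ell},\quad V_2=\sigma_\lambda(\ell)\mathcal N,\quad W_2=(\sigma_\lambda(2\ell)-\sigma_\lambda(\ell))\mathcal N .$$
This yields
$$\zeta(2\ell)\le2^{d}\,2^{-3d/2}\,\zeta(\ell)+o(1)=2^{-d/2}\zeta(\ell)+o(1).$$
Taking upper limits shows that $\zeta(t)\to0$.

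This holds for every $\lambda$. By the Cramér–Wold device,
$$t^{-d/2}\big(L_t-\mu(t),\ N_t-t^d\big)\Longrightarrow(\sigma\mathcal N+\alpha\mathcal N',\ \mathcal N'),\tag{30}$$
where $\mathcal N'$ is an independent standard normal variable.

For an odd number of points, adding a corner and omitting the best point give costs that differ by at most $\sqrt d\,t=o(t^{d/2})$, by (3). So (30), after rescaling, proves the Poisson assertion of Theorem 1.

### 5.4 Fixed sample size

Let $t=n^{1/d}$. Let $U_j$ consist of the first $j$ terms of an independent uniform sequence in $Q$, and put
$$W_j=n^{-1/2}\big(L_Q(U_j)-\mu(t)\big).$$
Fix $\delta\in(0,1)$ and let $r=\lceil\delta^2n\rceil$. Let $n\le j\le n+\delta\sqrt n$, and condition on $U_{n-r}$.

For large $n$, (7) shows that $W_j$ and $W_n$ are each within $C\delta^{1-2/d}$ of their conditional means in $L^2$. By (6), these conditional means differ by at most
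$$Cn^{-1/2}\big(t+\delta\sqrt n\,t\,r^{-1/d}\big)\le C\delta^{1-2/d}+o(1).$$
Hence $\|W_j-W_n\|_2\le C\delta^{1-2/d}+o(1)$, uniformly over such $j$.

Let $N$ be an independent Poisson$(n)$ variable. For bounded 1-Lipschitz $f$ it follows that
$$\big|\mathbb Ef(W_n)-\mathbb E[f(W_N)\mid n\le N\le n+\delta\sqrt n\,]\big|\le C\delta^{1-2/d}+o(1).$$
By (30), the conditional expectation tends to $\mathbb E[f(\sigma\mathcal N+\alpha\mathcal N')\mid0\le\mathcal N'\le\delta]$. Letting $\delta\to0$ shows that $W_n\Rightarrow\sigma\mathcal N$.

By (7), $W_n-\mathbb EW_n$ is bounded in every $L^p$. Since $W_n$ is tight, $\mathbb EW_n$ is bounded. Thus $W_n$ is bounded in every $L^p$, all its moments converge, and in particular $\mathbb EW_n\to0$.

Finally, under scaling to the unit cube, $L_Q(U_n)=t\Lambda_n+O(t)$, and $t/\sqrt n=n^{1/d-1/2}\to0$. This proves Theorem 1. ∎

## References

[AW] M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, *Comm. Math. Phys.* 130 (1990), 489–528.

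[C] S. Chatterjee, A short survey of Stein's method, *Proceedings of the ICM*, Seoul, 2014.

[DHP] P. Dario, M. Harel and R. Peled, Quantitative disorder effects in low-dimensional spin systems, *Comm. Math. Phys.* 405 (2024).

[EJ] J. Edmonds and E. L. Johnson, Matching, Euler tours and the Chinese postman, *Math. Programming* 5 (1973), 88–124. See also A. Schrijver, *Combinatorial Optimization*, Springer, 2003, Chapter 29.

[F] Feng, Variance bounds for minimum perfect matching problem by random walk on multinomial distribution, arXiv:2610.14337 (2026).

[KL] H. Kesten and S. Lee, The central limit theorem for weighted minimal spanning trees on random points, *Ann. Appl. Probab.* 6 (1996), 495–527.

[KR] K. Krishnan and G. Ray, Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$, arXiv:2406.13089 (2024).

[LP] G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

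[N] R. Neininger, Refined Quicksort asymptotics, *Random Structures & Algorithms* 46 (2015), 346–361.

[P] C. H. Papadimitriou, The probabilistic analysis of matching heuristics, *Proc. 15th Allerton Conference on Communication, Control and Computing*, 368–378.

[R] W. T. Rhee, On the fluctuations of simple matching, *Oper. Res. Lett.* 16 (1994), 27–32.

[St] J. M. Steele, *Probability Theory and Combinatorial Optimization*, SIAM, 1997.

[Su] Z.-Y. Su, A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization, arXiv:2611.31241 (2026).

[Y] J. E. Yukich, *Probability Theory of Classical Euclidean Optimization Problems*, Lecture Notes in Mathematics 1675, Springer, 1998.
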